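\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remk}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Sym}{\mathbb S}
\newcommand{\X}{\mathcal X}
\newcommand{\U}{\mathcal U}
\newcommand{\Z}{\mathcal Z}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\tr}{\operatorname{tr}}
\numberwithin{equation}{section}

\begin{document}

\title[Gradient flow of neo-Hookean energies]{On Lipschitz solutions for the gradient flow of neo-Hookean energies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the gradient flow and the equilibrium equations of the neo-Hookean energy in all dimensions $n\ge2$. Two cases are treated: the incompressible material, and compressible materials whose energy blows up as the Jacobian tends to zero. These systems have no backward regime, yet we show that they are as flexible as forward-backward equations. Every $C^1$ path of deformations is a uniform limit of Lipschitz solutions that are homeomorphisms in space and nowhere $C^1$. In particular, the initial-boundary value problem has infinitely many global Lipschitz solutions for every $C^1$ initial deformation, and the same is true of the equilibrium problem. The proof combines a Baire category method with laminates of the inverse deformation along which the shape stays bounded while the pressure grows.
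\end{abstract}
\maketitle

\section{Introduction}

Relaxation toward equilibrium is often described by a diffusion system
\begin{equation}\label{de}
u_t=\dv (A(Du))\quad\mbox{in $\Omega_T=\Omega\times(0,T)$},
\end{equation}
where $\Omega\subset\R^n$ is a bounded domain and $u$ takes values in $\R^N$. If $A=DW$, this is the $L^2$-gradient flow of $\int_\Omega W(Du)\,dx$. For convex $W$, the theory of monotone operators provides exactly one solution. Without convexity, even existence is in doubt.

When $N=1$, a non-convex $W$ makes (\ref{de}) forward-backward parabolic. H\"ollig \cite{Ho} and Zhang \cite{Zh} found infinitely many solutions in one space dimension. Kim and Yan \cite{KY} reached all dimensions by a Baire category method. For fluxes of Perona-Malik type on convex domains, they obtained infinitely many Lipschitz solutions from every smooth, compatible, non-constant datum. There the backward regime destroys uniqueness, and it also supplies the freedom from which existence is derived.

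For systems, the central non-convex energies are the polyconvex ones of elasticity \cite{B1}, which have no backward regime. Irregular solutions can occur all the same. M\"uller and \v Sver\'ak \cite{MS2} constructed a strongly quasiconvex integrand with nowhere $C^1$ Lipschitz critical points, and Sz\'ekelyhidi \cite{Sz} constructed a strongly polyconvex one. Parabolic versions are due to M\"uller, Rieger and \v Sver\'ak \cite{MRS}, Yan \cite{Y1,Y2}, and Guo, Kim and Yan \cite{GKY}; see also \cite{LY}. In these examples the integrand is built around a chosen finite configuration of matrices. It is not required to be frame-indifferent or to keep the Jacobian positive, and the data are special. This leaves two questions. Does such behavior occur in a standard model of elasticity? If so, does it yield existence for arbitrary data, as in the scalar case?

We answer both questions affirmatively for the neo-Hookean model. Let $N=n\ge2$ and consider
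\begin{equation}\label{flow}
u_t=\dv\,(Du-\pi\cof Du)\quad\mbox{in $\Omega_T$}
\end{equation}
in the following two cases.

\smallskip
\textbf{Case I} (incompressible). Here $\det Du=1$, and the pressure $\pi$ is a Lagrange multiplier for the energy $\frac12|F|^2$.

\textbf{Case II} (compressible). Here $\det Du>0$ and $\pi=-h'(\det Du)$, so that (\ref{flow}) is (\ref{de}) for
\[
W(F)=\tfrac12|F|^2+h(\det F).
\]

In \textbf{Case II} we impose the following condition.

\smallskip
\textbf{Hypothesis (H).} The function $h\in C^3(0,\infty)$ satisfies
\[
h''(J)\ge c\,(J^{\alpha-2}+J^{-\gamma-2}),\qquad J|h'''(J)|\le Ch''(J),
\]
where $c,C,\gamma>0$, $\alpha>2$, and
\[
\vartheta:=\frac1{\alpha-1}+\frac{2-2/n}{\gamma+1}<1 .
\]

The model example is $h(J)=c_1J^\alpha+c_2J^{-\gamma}$ with $c_1,c_2>0$. Any $\alpha\ge3$ and $\gamma\ge2$ are allowed for $n=2,3$, and any $\alpha,\gamma\ge3$ for all $n$. The energy $W$ is frame-indifferent, isotropic and strongly polyconvex, and it tends to infinity as $\det F\to0^+$. It satisfies the Legendre-Hadamard condition with constant $1$.

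Let $\Omega,\Omega'\subset\R^n$ be bounded domains with $C^1$ boundaries. A \emph{deformation} is a $C^1$ diffeomorphism of $\bar\Omega$ onto $\bar\Omega'$ whose Jacobian is $1$ in \textbf{Case I} and positive in \textbf{Case II}. We call $u\in W^{1,\infty}(\Omega_T;\R^n)$ a \emph{Lipschitz solution} if:
\begin{itemize}
\item[(i)] each $u(\cdot,t)$ is a homeomorphism of $\bar\Omega$ onto $\bar\Omega'$, whose inverse is Lipschitz in \textbf{Case I} and lies in $W^{1,m}$ for all $m<\infty$ in \textbf{Case II};
\item[(ii)] the condition on $\det Du$ holds a.e., and (\ref{flow}) holds in distributions with $\pi\in L^m(\Omega_T)$ for all $m<\infty$.
\end{itemize}
We say that $u$ is \emph{nowhere $C^1$} if, for some $c_0>0$, the essential oscillation of $Du$ exceeds $c_0$ on every ball in its domain.

\begin{thm}\label{thm:1}
In both cases, for every deformation $u_0$ and every $T>0$, system $(\ref{flow})$ has infinitely many nowhere $C^1$ Lipschitz solutions with $u=u_0$ on $\Omega\times\{0\}$ and on $\partial\Omega\times(0,T)$.
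\end{thm}

This is the special case $\bar u(x,t)=u_0(x)$ of the following $h$-principle.

\begin{thm}\label{thm:2}
Let $\bar u\in C^1(\bar\Omega_T;\R^n)$ be such that each $\bar u(\cdot,t)$ is a deformation, and let $\varepsilon>0$. In both cases, system $(\ref{flow})$ has uncountably many nowhere $C^1$ Lipschitz solutions satisfying
\[
u=\bar u\;\mbox{ on $\partial\Omega_T$},\qquad \|u-\bar u\|_{L^\infty}\le\varepsilon,\qquad \|u_t-\bar u_t\|_{L^\infty}\le\varepsilon .
\]
\end{thm}

The boundary $\partial\Omega_T$ includes the final time. Thus the solutions obtained for Theorem \ref{thm:1} return to $u_0$ and can be continued for all $t>0$. We also have a stationary result, in which solutions are defined as above with $t$ omitted.

\begin{thm}\label{thm:3}
In both cases, for every deformation $u_0$ and every $\varepsilon>0$, the system $\dv(Du-\pi\cof Du)=0$ in $\Omega$ has uncountably many nowhere $C^1$ Lipschitz solutions with $u=u_0$ on $\partial\Omega$ and $\|u-u_0\|_{L^\infty}\le\varepsilon$.
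\end{thm}

To our knowledge, these are the first nowhere $C^1$ homeomorphic solutions in a standard model of elasticity. We also know of no earlier existence theorem for (\ref{flow}) that is global in time and allows arbitrary smooth data. Even in the stationary problem of \textbf{Case II}, the direct method is not known to produce a weak solution, because minimizers are not known to satisfy the weak Euler-Lagrange equation \cite{B2}. Theorem \ref{thm:3} should be contrasted with the partial regularity of area-preserving minimizers \cite{EG}, the maximum principles for smooth compressible equilibria \cite{BOP}, and the uniqueness of smooth equilibria with affine boundary values on star-shaped domains \cite{KS}.

We do not claim that our solutions minimize the energy, obey an energy inequality, or have bounded pressure. Hypothesis (H) excludes the common choice $h(J)=-\log J+c(J-1)^2$. For such functions we prove the theorems only for certain affine data; see Remark \ref{rem:other}.

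The Baire category scheme is that of \cite{KY}, which builds on \cite{Ki}. The volume-preserving oscillations are those of \cite{MS1}, and our subsolutions carry a positive stress defect, as in the work on the Euler equations begun in \cite{DS}. The new part is the geometry. We work with the inverse deformation and the Cauchy stress, for which the balance of angular momentum is a linear constraint. Instead of a closed $T_N$-configuration, we use laminates of infinite order. At each step a fixed fraction of the material is put on the constitutive set, while the remainder keeps its shape and its pressure grows. These resemble the staircase laminates of Faraco \cite{Fa}. Their existence reduces to a spanning property of tangent vectors, which we check by hand.

Section \ref{sec:approach} reduces existence to a density property of subsolutions. Section \ref{sec:geometry} contains the geometric analysis. The density property is established in Section \ref{sec:density}, and the main theorems are proved in Section \ref{sec:proofs}. The two cases are handled in parallel throughout.

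\section{Existence by a density approach}\label{sec:approach}

Fix $\bar u$ and $\varepsilon$ as in Theorem \ref{thm:2}, and put $Q=\Omega'\times(0,T)$. We write $\Sym$ for the symmetric $n\times n$ matrices and $a\otimes b$ for the matrix $(a_ib_j)$.

\subsection{Spatial form of the system}
For a matrix $G$ with positive determinant, set
\begin{equation}\label{notation}
\begin{gathered}
\varrho=\det G,\qquad \mu=\varrho^{1-2/n},\qquad B=\varrho^{2/n}(G^TG)^{-1},\\
\sigma(G)=\mu B-p(\varrho)I .
\end{gathered}
\end{equation}
Here $p=0$ in \textbf{Case I} and $p(\varrho)=-h'(1/\varrho)$ in \textbf{Case II}. The \emph{shape} $B$ is positive definite with $\det B=1$. If $F=G^{-1}$, then
\[
\sigma(G)\cof F=F-p(\varrho)\cof F .
\]
In \textbf{Case II}, Hypothesis (H) gives
\begin{equation}\label{p}
p'(\varrho)\ge c\,(\varrho^{\gamma}+\varrho^{-\alpha}),\qquad \varrho|p''(\varrho)|\le Cp'(\varrho).
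\end{equation}
By the second inequality, $p'$ varies by at most a fixed factor on each interval $[\varrho/2,2\varrho]$.

The \emph{state space} $\Z$ consists of the pairs $z=(G,S)$ with $S\in\Sym$, where $\det G=1$ in \textbf{Case I} and $\det G>0$ in \textbf{Case II}. Define
\[
R=S-\sigma(G),\qquad K=\{z\in\Z\;|\;R=0\},\qquad g_0(z)=\min\{1,|R|\}.
\]
A set $U\subset\Z$ is \emph{controlled} if $\varrho^{-1}+|B|+|R|/\mu$ is bounded on $U$. In \textbf{Case II} this allows $\varrho$ to be unbounded.

\begin{defn}\label{def:sub}
Let $U\subset\Z$ be open and controlled. A \emph{subsolution} is a triple $\xi\in C^1(\bar Q;\R^n)$, $S\in C(\bar Q;\Sym)$, $q\in C(\bar Q)$, with $q=0$ in \textbf{Case II}, such that:
\begin{itemize}
\item[(a)] each $\xi(\cdot,t)$ is the inverse of a deformation $u(\cdot,t)$, with $u=\bar u$ near $\partial\Omega_T$ and $|u_t-\bar u_t|<\varepsilon$ on $\bar\Omega_T$;
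\item[(b)] the state $z=(G,S)$, where $G=D\xi$, lies in $U$ at every point of $\bar Q$;
\item[(c)] for each $t$, $\dv(S-qI)=\varrho V$ in distributions on $\Omega'$, where $V=-G^{-1}\xi_t$.
\end{itemize}
Let $\U$ be the set of maps $u$ arising from subsolutions. For $\eta>0$, let $\U_\eta$ be the set of those arising from a subsolution with $\int_Qg_0(z)<\eta$.
\end{defn}

In \textbf{Case I} we may normalize $q(\cdot,t)$ to have mean zero. Put $P=q+p(\varrho)$. All compositions below are taken at fixed $t$, and $V=u_t\circ\xi$. Testing (c) with $\phi\circ\xi$, where $\phi\in C_c^\infty(\Omega_T;\R^n)$, and changing variables, we find
\begin{equation}\label{lagr}
u_t=\dv\big(Du-(P\circ u)\cof Du+(R\circ u)\cof Du\big)\quad\mbox{in $\Omega_T$}.
\end{equation}

\begin{lem}\label{lem:bounds}
The set $\U$ is bounded in $W^{1,\infty}(\Omega_T;\R^n)$. For each $m<\infty$, the norms of $P(\cdot,t)$ and $\varrho(\cdot,t)$ in $L^m(\Omega')$ are bounded independently of $t$ and of the subsolution.
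\end{lem}

\begin{proof}
Since $U$ is controlled, $|G^{-1}|^2=\varrho^{-2/n}\tr B$ is bounded. Together with (a), this proves the first assertion.

Fix $t$ and $m\ge2$, and let $\bar P$ be the mean of $P$. We use Ne\v cas' inequality \cite{Ne}: on a bounded Lipschitz domain, $\|P-\bar P\|_{L^m}\le C\|\nabla P\|_{W^{-1,m}}$ for $1<m<\infty$. By (c),
\[
\nabla P=\dv(\mu B+R)-\varrho V .
\]
Choose $m_1\in(1,m)$ with $L^{m_1}\subset W^{-1,m}$. Since $\int_{\Omega'}\varrho=|\Omega|$, H\"older's inequality gives
\[
\|P-\bar P\|_{L^m}\le C\big(\|\mu\|_{L^m}+\|\varrho\|_{L^{m_1}}\big)\le C\big(1+\|\varrho\|_{L^m}^{\tau}\big)
\]
for some $\tau<1$. This settles \textbf{Case I}.

In \textbf{Case II}, $\varrho$ is bounded below, and $\varrho\le2|\Omega|/|\Omega'|$ on at least half of $\Omega'$. So $|P|\le C$ on that half, whence $\|P\|_{L^m}\le C(1+\|P-\bar P\|_{L^m})$. Also $\varrho\le C(1+|P|)$ by (\ref{p}). Therefore $\|P\|_{L^m}\le C(1+\|P\|_{L^m}^\tau)$, and both bounds follow.
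\end{proof}

\subsection{The general existence theorem}
Let $\X$ be the closure of $\U$ in $C(\bar\Omega_T;\R^n)$. Every $u\in\X$ is Lipschitz, equals $\bar u$ on $\partial\Omega_T$, and satisfies $\|u_t-\bar u_t\|_{L^\infty}\le\varepsilon$.

\begin{thm}\label{thm:baire}
Suppose that $\U\ne\emptyset$ and that $\U_\eta$ is dense in $\U$ under the $L^\infty$-norm for each $\eta>0$. Then the Lipschitz solutions form a residual subset of $\X$.
\end{thm}

\begin{proof}
1. Extend $u-\bar u$ by zero and mollify it. This exhibits $D\colon\X\to L^1(\Omega_T)$ as a pointwise limit of continuous maps on a complete metric space. By Baire's theorem, its points of continuity form a residual set.

2. Let $u$ be such a point, and choose $u_j\in\U_{1/j}$ with $u_j\to u$ uniformly. Along a subsequence, $Du_j\to Du$ a.e.\ and in every $L^m$. Since $dx=\varrho_j\,dy$, Lemma \ref{lem:bounds} shows that $\pi_j=P_j\circ u_j$ and $1/\det Du_j$ are bounded in every $L^m(\Omega_T)$. So $\det Du>0$ a.e.\ by Fatou's lemma, and $\det Du=1$ in \textbf{Case I}. We may assume that $\pi_j\rightharpoonup\pi$ in every $L^m$. In \textbf{Case II}, the a.e.\ convergence gives $\pi=-h'(\det Du)$.

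We have $R_j\to0$ in measure on $Q$ and $|R_j|\le C\mu_j$. By Lemma \ref{lem:bounds},
\[
\int_{\Omega_T}|R_j\circ u_j|=\int_Q|R_j|\varrho_j\to0 .
\]
Passing to the limit in (\ref{lagr}) yields (\ref{flow}).

3. Since $|D\xi_j|\le C\varrho_j^{1/n}$, for each $t$ the maps $\xi_j(\cdot,t)$ are bounded in every $W^{1,m}(\Omega')$, and in $W^{1,\infty}(\Omega')$ in \textbf{Case I}. A subsequence converges uniformly, and its limit is a two-sided inverse of $u(\cdot,t)$.
\end{proof}

\section{Geometry of the constitutive set}\label{sec:geometry}

\subsection{Wave segments and relaxing sets}
A \emph{wave segment} with normal $\nu$, $|\nu|=1$, is a compact line segment in $\Z$ of the form
\[
s\mapsto\big(G(I+s\,b\otimes\nu),\;S+s\Sigma\big),\qquad b\in\R^n,\;\Sigma\in\Sym,
\]
where
\[
b\cdot\nu=0,\;\;\Sigma\nu\in\R\nu\quad(\textbf{Case I}),\qquad\qquad\Sigma\nu=0\quad(\textbf{Case II}).
\]
The form does not depend on the base point chosen on the line. The \emph{translations} $(G,S)\mapsto(G'G,S+S')$, with $(G',S')\in\Z$, act transitively on $\Z$ and preserve wave segments. Since $n\ge2$, a segment on which $G$ is constant and $\Sigma$ has rank one is a wave segment in both cases.

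\begin{defn}
An open controlled set $U\subset\Z$ is \emph{relaxing} if $g=0$ is the only function on $U$ that satisfies $0\le g\le g_0$ and is convex on every wave segment contained in $U$. Let $\mathcal H$ be the union of all relaxing sets.
\end{defn}

\begin{lem}\label{lem:H}
Finite unions and connected components of relaxing sets are relaxing. If both ends of a wave segment lie in $\mathcal H$, then the whole segment does.
\end{lem}

\begin{proof}
For a union, restrict $g$ to each member. For a component, extend $g$ by zero. Now let a relaxing set $U$ contain both ends of a wave segment. Add to $U$ the images of the segment under all translations in a small open neighborhood of the identity. The new set is open and controlled. It is relaxing, because the translated ends lie in $U$.
\end{proof}

\subsection{Segments ending on $K$}
Let $z=(G,S)$ have $R$ positive definite, and let $|\nu|=1$. Write
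\[
B_\nu=\nu\cdot B\nu,\qquad R_\nu=\nu\cdot R\nu,\qquad (R\nu)^\perp=R\nu-R_\nu\nu .
\]
In \textbf{Case I}, put $\beta=\Pi=0$. In \textbf{Case II}, define $\beta$ and $\Pi$ by
\begin{equation}\label{beta}
-\frac{\beta}{1+\beta}\,\mu B_\nu+\Pi=R_\nu,\qquad \Pi=p(\varrho)-p((1+\beta)\varrho).
\end{equation}
The left side of the first equation is strictly decreasing in $\beta>-1$. It vanishes at $0$ and tends to $+\infty$ at $-1$. So there is exactly one solution, and it lies in $(-1,0)$. In both cases, set
\[
\kappa=\frac{\mu B_\nu}{1+\beta},\qquad a=\frac{(R\nu)^\perp}{\kappa},\qquad b=\beta\nu-a,
\]
and, for $-1\le s\le1$,
\[
G_s=G(I+s\,b\otimes\nu),\qquad S_s=(1-s)S+s\,\sigma(G_1),\qquad z_s=(G_s,S_s).
\]
Since $G_s^{-1}=\big(I-\frac{s}{1+s\beta}\,b\otimes\nu\big)G^{-1}$, we have $\varrho_s=(1+s\beta)\varrho$ and
\begin{equation}\label{Bs}
\mu_sB_s=\mu\Big[(1+s\beta)B-s(b\otimes B\nu+B\nu\otimes b)+\frac{s^2B_\nu}{1+s\beta}\,b\otimes b\Big].
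\end{equation}
Hence
\begin{equation}\label{traction}
\sigma(G_1)\nu=\sigma(G)\nu-\kappa b+\Pi\nu .
\end{equation}
The right side equals $S\nu-R_\nu\nu$ in \textbf{Case I} and $S\nu$ in \textbf{Case II}. Thus $z_s$ runs along a wave segment with $z_0=z$ and $z_1\in K$. From (\ref{Bs}) we also obtain
\begin{equation}\label{Rs}
R_s=(1-s)R+\frac{s(1-s)}{1+s\beta}\,\kappa\,b\otimes b+\big[p(\varrho_s)-p(\varrho)+s\Pi\big]I .
\end{equation}

Formula (\ref{traction}) holds for any state and any permitted $b$, with $\beta=b\cdot\nu$. By the monotonicity in (\ref{beta}), it shows that a state is joined to at most one point of $K$ by a wave segment with normal $\nu$. So $z_s$ determines $z_1$, and for $s<1$ it determines $z$. By invariance of domain,
\begin{equation}\label{open}
\mbox{for fixed $\nu$ and $s\in[0,1)$, the map $z\mapsto z_s$ is open on $\{R>0\}$.}
\end{equation}

\subsection{An invariant region}
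Call $(B,Y)$ a \emph{good pair} if:
\begin{itemize}
\item $B\in\Sym$ is positive definite with $\det B=1$;
\item $Y\in\Sym$ has eigenvalues $0<y_1<\dots<y_n$;
\item the unit eigenvectors $e_i$ of $Y$ satisfy $e_i\cdot Be_j\ne0$ for all $i\ne j$.
\end{itemize}
This is an open condition. If $B\ne I$, it holds for a dense set of positive definite $Y$, since each off-diagonal entry of $O^TBO$ is a nonzero analytic function of $O\in SO(n)$.

The next result is the heart of the paper.

\begin{thm}\label{thm:core}
Let $(B_*,Y_*)$ be a good pair and let $0<\varrho_0<1$. There are a neighborhood $\mathcal D$ of $(B_*,Y_*)$ and numbers $r,\Lambda_0>0$ with the following property. If $\Lambda\ge\Lambda_0$ and
\[
M=M(\varrho)=r\varrho^{1-2/n}+\Lambda/\varrho,
\]
then the set
\[
U_0=\{z\in\Z\;|\;\varrho>\varrho_0,\;(B,R/M)\in\mathcal D\}
\]
is contained in $\mathcal H$.
\end{thm}

\begin{proof}
Write $Y=R/M$, and use the coordinates $\chi=(\log B,Y)$, in which $\log B$ is trace-free. Let $\mathcal D$ be an open ball $|\chi-\chi_*|<d$ whose closure consists of good pairs. In Steps 1--3, the constants $c,C$ do not depend on $r\ge1$, $\Lambda\ge0$, $z\in U_0$ or $\nu$.

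1. \emph{Size of the parameters.} In \textbf{Case II}, (\ref{beta}) and (\ref{p}) give
\begin{equation}\label{Pi}
\varrho p'(\varrho)|\beta|\le C\,\Pi\le CM,\qquad\quad \varrho p'(\varrho)|\beta|\ge c\,\Pi\;\;\mbox{ if $|\beta|\le\tfrac12$}.
\end{equation}
Put $\omega_\nu=\kappa/M$, so that $a=(Y\nu)^\perp/\omega_\nu$. We claim that
\begin{equation}\label{omega}
\omega_\nu\le\omega(r),\qquad\mbox{where $\omega(r)\to0$ as $r\to\infty$.}
\end{equation}
If $|\beta|\le\frac12$, then $\omega_\nu\le C/r$. Otherwise $\varrho_1=(1+\beta)\varrho<\varrho/2$. Integrating the lower bound in (\ref{p}) over $(\varrho/2,\varrho)$ and over $(\varrho_1,2\varrho_1)$, we get
\[
\varrho^{\gamma+1}+\varrho_1^{1-\alpha}\le C\,\Pi\le CM .
\]
Hence $\kappa\le C\varrho^{2-2/n}/\varrho_1\le CM^{\vartheta}$. Since $\vartheta<1$ and $M\ge cr$, the claim follows.

2. \emph{Tangent vectors.} Let a dot denote $d/ds$ at $s=0$ along $z_s$. By (\ref{Bs}) and (\ref{Rs}),
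\begin{equation}\label{exact}
\begin{split}
\dot B&=\tfrac2n\beta B-b\otimes B\nu-B\nu\otimes b,\\
\dot Y&=-Y+\omega_\nu\,b\otimes b+\frac{\Pi-\varrho p'|\beta|}{M}\,I+|\beta|\,\frac{\varrho M'}{M}\,Y .
\end{split}
\end{equation}
We have $|\varrho M'|\le M$ and $\omega_\nu|a|\le C$. With (\ref{Pi}) and (\ref{omega}), this gives
\begin{equation}\label{lead}
\dot B=a\otimes B\nu+B\nu\otimes a+O(1),\qquad \dot Y=\omega_\nu\,a\otimes a+O(1).
\end{equation}

Take $\nu=e_1$, the eigenvector for the least eigenvalue $y_1$ of $Y$. Then $a=0$, so $\dot B$ and $\dot Y$ are bounded. We claim that, for large $r$ and for $\Lambda\ge\Lambda_0(r)$,
\begin{equation}\label{neg}
\dot Y\le-cI\quad\mbox{when $\nu=e_1$.}
\end{equation}
In \textbf{Case I}, $\dot Y=-Y$. In \textbf{Case II}, (\ref{beta}) gives $\Pi/M=y_1-|\beta|\omega_\nu$. Therefore
\[
\dot Y\le\Big(C\omega(r)-\frac{\varrho p'|\beta|}{M}\Big)I+|\beta|\,\frac{\varrho M'}{M}\,Y,
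\]
and for large $r$, (\ref{Pi}) shows that $\varrho p'|\beta|/M\ge c$ whenever $|\beta|\le\frac12$.

If $\Lambda/\varrho\ge3r\mu$, then $\varrho M'\le-M/2$. The last term above is then at most $-\frac12|\beta|y_1I$, and (\ref{neg}) follows whether or not $|\beta|\le\frac12$.

If $\Lambda/\varrho<3r\mu$, then $M<4r\mu$ and $\varrho^{2-2/n}>\Lambda/(3r)$. By (\ref{p}), we can choose $\Lambda_0(r)$ so large that this forces $\varrho p'\ge rM$. Then $|\beta|\le C/r$ by (\ref{Pi}), and (\ref{neg}) follows again.

3. \emph{Spanning.} We show that, for some $r$ and some $c_1>0$,
\begin{equation}\label{span}
\max_{|\nu|=1}\,\ell\cdot\dot\chi\ge c_1
\end{equation}
for all $\Lambda\ge\Lambda_0(r)$, all $z\in U_0$ and all unit vectors $\ell$ in the space of $\chi$.

Suppose not. Then for $r=j\to\infty$ there are $\Lambda_j\ge\Lambda_0(j)$, states $z^j$ and unit vectors $\ell_j$ such that $\ell_j\cdot\dot\chi\le1/j$ for every $\nu$. Along a subsequence, $(B^j,Y^j)$ converges to a good pair $(B,Y)$, the eigenvectors $e_i^j$ of $Y^j$ converge to $e_i$, and $\ell_j\to\ell$. The limit $\ell$ acts on tangent vectors at $(B,Y)$ as a nonzero functional $L:\dot B+H:\dot Y$, with $L,H\in\Sym$. We test with three kinds of normals.

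(i) Fix $i$ and a unit vector $e\perp e_i$. Choose unit vectors $e^j\perp e_i^j$ tending to $e$, and take
\[
\nu=\cos\tau_j\,e_i^j+\sin\tau_j\,e^j,\qquad \tau_j=\omega(j)^{1/2}.
\]
Then $(Y^j\nu)^\perp=\tau_j\big((Y-y_iI)e+o(1)\big)$. Hence $|a|\to\infty$ and $\omega_\nu|a|\to0$. Dividing by $|a|$ and using (\ref{lead}), we obtain
\[
(Y-y_iI)e\cdot LBe_i\le0 .
\]
The map $Y-y_iI$ is invertible on $e_i^\perp$, and $e$ is arbitrary, so $LBe_i\in\R e_i$. Thus $\Delta=LB$ is diagonal in the basis $(e_i)$. Since $L$ is symmetric, $\Delta$ commutes with $B$. As all off-diagonal entries of $B$ are nonzero, $\Delta$ is a multiple of $I$. So $L$ is a multiple of $B^{-1}$, and it annihilates the tangent space $\{\dot B\,|\,B^{-1}:\dot B=0\}$. In particular $H\ne0$.

(ii) Fix $\nu$ and multiply by $\omega_\nu$. By (\ref{lead}) and (i), we obtain $a_0\cdot Ha_0\le0$ for $a_0=(Y\nu)^\perp$. Let $v=\sum v_ie_i$ have all $v_i\ne0$. There is a number $y\in(y_1,y_2)$ with $\sum v_i^2/(y_i-y)=0$. For $\nu$ parallel to $(Y-yI)^{-1}v$, we have $\nu\perp v$, and $a_0$ is a nonzero multiple of $v$. Such $v$ are dense, so $H\le0$.

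(iii) Take $\nu=e_1^j$. By (i), (ii) and (\ref{neg}),
\[
\liminf_{j\to\infty}\ell_j\cdot\dot\chi\ge c\,\tr(-H)>0 .
\]
This contradiction proves (\ref{span}).

4. \emph{Invariance.} Fix $r$ as in Step 3 and fix $\Lambda\ge\Lambda_0(r)$. Constants may now depend on $r$ and $\Lambda$. On $U_0$ we have $\mu\le M\le C\mu$, and so
\[
|b|\le C,\qquad 1+\beta=\frac{\mu B_\nu}{\omega_\nu M}\ge c .
\]
For $|s|\le\frac12$, (\ref{p}) and (\ref{Pi}) give $|\frac{d^2}{ds^2}p(\varrho_s)|\le CM$. By (\ref{Bs}) and (\ref{Rs}), the first and second derivatives of $s\mapsto\chi(z_s)$ are then bounded for $|s|\le\frac12$, uniformly in $z\in U_0$ and $\nu$.

We claim that there is a $\delta>0$ such that
\begin{equation}\label{inv}
\mbox{for each $z\in U_0$ there is a normal $\nu$ with $z_{-\delta}\in U_0$.}
\end{equation}
First, $\varrho_{-\delta}\ge\varrho>\varrho_0$ because $\beta\le0$. If $|\chi-\chi_*|<d/2$, any $\nu$ works for small $\delta$. Otherwise, apply (\ref{span}) with $\ell$ in the direction of $\chi-\chi_*$. For the resulting $\nu$,
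\[
|\chi(z_{-\delta})-\chi_*|^2\le|\chi-\chi_*|^2-c_1d\,\delta+C\delta^2,
\]
which is less than $d^2$ for small $\delta$.

5. \emph{Conclusion.} Let
\[
U=\{z_s\;|\;z\in U_0,\;|\nu|=1,\;0\le s<1\}\supset U_0 .
\]
This set is open by (\ref{open}). It is controlled by (\ref{Bs}), (\ref{Rs}) and the bounds of Step 4, since $c\varrho\le\varrho_s\le\varrho$ and $|p(\varrho_s)-p(\varrho)|\le\Pi$.

Let $g$ be convex on the wave segments in $U$, with $0\le g\le g_0$. Since $g_0(z_1)=0$, convexity gives
\begin{equation}\label{decay}
g(z_s)\le(1-s)g(z)\qquad(z\in U_0,\;0\le s<1).
\end{equation}
Given $z\in U_0$, choose $\nu$ by (\ref{inv}). The segment from $z_{-\delta}$ to $K$ with normal $\nu$ ends at $z_1$, and it passes through $z$ at the parameter $\delta/(1+\delta)$. So (\ref{decay}), applied to $z_{-\delta}$, yields
\[
\sup_{U_0}g\le\frac1{1+\delta}\,\sup_{U_0}g .
\]
As $g$ is bounded, it vanishes on $U_0$, and then on $U$ by (\ref{decay}). Hence $U$ is relaxing.
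\end{proof}

\subsection{Covering arbitrary states}

\begin{pro}\label{pro:cover}
For every compact set $\mathcal K\subset\Z$, there are a number $\lambda>0$ and a relaxing set that contains $(G,S+\lambda I)$ for all $(G,S)\in\mathcal K$.
\end{pro}

\begin{proof}
By compactness and Lemma \ref{lem:H}, it suffices to prove the following for each $G_0$. There is a neighborhood of $G_0$ such that $(G,S+\lambda I)\in\mathcal H$ for all $G$ in it, all $S$ in any given bounded set, and all sufficiently large $\lambda$.

1. Suppose that the shape $B_0$ of $G_0$ is not $I$. Choose a basis $A_k$ of $\Sym$ made of rank-one matrices, and a parallelepiped
\[
\Big\{Y_0+\sum t_kA_k\;\Big|\;|t_k|\le\tau\Big\}
\]
that contains $I$ and consists of positive definite matrices. After a small change of $Y_0$, each vertex $Y_l$ forms a good pair with $B_0$.

Apply Theorem \ref{thm:core} to each pair $(B_0,Y_l)$, with $\varrho_0<\min\{1,\det G_0\}$. For $G$ near $G_0$ and $\lambda$ large, we can choose $\Lambda\ge\Lambda_0$ so that $M(\det G)=\lambda$. The state $(G,S+\lambda Y_l)$ then has
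\[
R/M=Y_l+(S-\sigma(G))/\lambda,
\]
so it lies in $\mathcal H$ for large $\lambda$. Segments with $G$ fixed and direction $A_k$ are wave segments. Applying Lemma \ref{lem:H} in one direction $A_k$ after another, we find that $(G,S+\lambda Y)\in\mathcal H$ for all $Y$ in the parallelepiped, and in particular for $Y=I$.

2. Suppose that $B_0=I$. Let $e,\nu$ be orthogonal unit vectors. The state $(G,S+\lambda I)$ is the midpoint of the wave segment with ends
\[
\big(G(I\pm e\otimes\nu),\,S+\lambda I\big).
\]
Step 1 applies to both ends, and Lemma \ref{lem:H} completes the proof.
\end{proof}

\section{Density of $\U_\eta$ in $\U$}\label{sec:density}

\subsection{A right inverse of the divergence}
For a bounded vector field $f$ with compact support in $\R^n$, let $v$ be its Newtonian potential, so that $\Delta v=f$. Set
\[
\mathcal Af=Dv+Dv^T-(\dv v)I .
\]
Then $\mathcal Af$ is symmetric and continuous, and $\dv\mathcal Af=f$. The operator $\mathcal A$ is a convolution with a kernel bounded by $C|y|^{1-n}$. We apply it at each fixed time.

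\subsection{The oscillation lemma}
Let $(\xi,S,q)$ be a subsolution with state $z$. A \emph{splitting} at $w_0\in Q$ is a wave segment $[z_-,z_+]\subset U$, possibly a single point, together with weights $\lambda_\pm>0$ such that
\[
\lambda_-+\lambda_+=1,\qquad z(w_0)=\lambda_-z_-+\lambda_+z_+ .
\]

\begin{lem}\label{lem:osc}
To each splitting and each tolerance $\eta>0$ there corresponds a radius $d>0$ with the following property. Take finitely many disjoint balls $O\subset\subset Q$. Suppose that each has a splitting at its center and a tolerance $\eta$, and that its radius is less than the corresponding $d$. Then there are subsolutions $(\xi_k,S_k,q_k)$ such that:
\begin{itemize}
\item[(a)] $\xi_k=\xi$ outside the balls, and $\xi_k\to\xi$ uniformly;
\item[(b)] for large $k$, each ball $O$ contains disjoint sets $O^\pm$ on which the new state is within $\eta$ of $z_\pm$, and $|O^\pm|\ge(1-\eta)\lambda_\pm|O|$.
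\end{itemize}
\end{lem}

\begin{proof}
1. Consider one ball $O$ with center $w_0$. Let $(G_0,S_0)=z(w_0)$ and $V_0=V(w_0)$. Write the segment as
\[
\big(G_0(I+s\,b\otimes\nu),\,S_0+s\Sigma\big),\qquad s_-\le s\le s_+,
\]
with $s_-<0<s_+$ and $\lambda_-s_-+\lambda_+s_+=0$. Put $\beta=b\cdot\nu$.

Choose a smooth periodic function $\theta\colon\R\to[s_-,s_+]$ with mean zero that equals $s_\pm$ on a fraction greater than $(1-\eta/2)\lambda_\pm$ of its period. Let $\theta_1,\theta_2$ be periodic, with $\theta_1'=\theta$ and $\theta_2'=\theta_1$. Choose $\zeta\in C_c^\infty(O;[0,1])$ equal to $1$ on a ball of measure greater than $(1-\eta/2)|O|$. Below, $\theta,\theta_1,\theta_2$ are evaluated at the phase $k\nu\cdot(y-tV_0)$.

2. We construct diffeomorphisms $\Psi_k(\cdot,t)$ of $\R^n$, equal to the identity outside $O$, such that
\begin{equation}\label{Psi}
\begin{gathered}
\Psi_k=y+O(1/k),\qquad D\Psi_k=I+\zeta\theta\,b\otimes\nu+O(1/k),\\
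\partial_t\Psi_k+D\Psi_kV_0=V_0+O(1/k).
\end{gathered}
\end{equation}
In \textbf{Case II}, take $\Psi_k=y+k^{-1}\zeta\theta_1b$. Its Jacobian is positive for large $k$, because $1+s\beta>0$ on $[s_-,s_+]$. Being a proper local diffeomorphism of $\R^n$, it is a diffeomorphism.

In \textbf{Case I}, let $\Psi_k(\cdot,t)$ be the time-one flow of the divergence-free field
\[
\Xi_k=k^{-2}(b\otimes\nu-\nu\otimes b)\nabla(\zeta\theta_2)=k^{-1}\zeta\theta_1b+O(k^{-2}),
\]
with $t$ frozen. This map preserves volume. Since $\nu\cdot\Xi_k=O(k^{-2})$, the phase changes by $O(1/k)$ along each trajectory. So $D\Xi_k$ stays within $O(1/k)$ of the initial value of $\zeta\theta\,b\otimes\nu$. As $(b\otimes\nu)^2=0$, this gives the first two estimates in (\ref{Psi}). In the coordinates $(y-tV_0,t)$ we have $\partial_t\Xi_k=O(1/k)$, which gives the third.

3. Put $\xi_k=\xi\circ\Psi_k$. By (\ref{Psi}), uniformly in $O$,
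\begin{equation}\label{new}
\begin{split}
D\xi_k&=G(I+\zeta\theta\,b\otimes\nu)+o(1),\\
V_k&=V_0+(I+\zeta\theta\,b\otimes\nu)^{-1}(V-V_0)+o(1).
\end{split}
\end{equation}
Since $(1+s\beta)(I+s\,b\otimes\nu)^{-1}=(1+s\beta)I-s\,b\otimes\nu$, it follows that
\[
\varrho_kV_k=\varrho V+\zeta\theta\varrho\,\big[\beta V-(\nu\cdot(V-V_0))\,b\big]+o(1).
\]
Let $\Sigma_0=\Sigma-(\nu\cdot\Sigma\nu)I$. Then $\Sigma_0\nu=0$, so $\dv(\zeta\theta\Sigma_0)=\theta\Sigma_0\nabla\zeta$. Define
\[
f_k=\varrho_kV_k-\varrho V-\theta\Sigma_0\nabla\zeta,
\]
\[
S_k=S+\zeta\theta\Sigma+\mathcal Af_k,\qquad q_k=q+\zeta\theta\,\nu\cdot\Sigma\nu .
\]
Then $\dv(S_k-q_kI)=\varrho_kV_k$, and $q_k=0$ in \textbf{Case II}.

The field $f_k$ is continuous and supported in $O$. Up to a term tending uniformly to zero, it is $\theta$ times a fixed continuous field. The products of this field with the translates of the kernel of $\mathcal A$ form a compact family in $L^1(\R^n)$. Since $\theta$ has mean zero, the Riemann-Lebesgue lemma gives $\mathcal Af_k\to0$ uniformly on $\bar Q$.

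4. Carry out this construction in all the balls at once, adding the corrections $\mathcal Af_k$. Outside the balls, the new state converges uniformly to $z$, whose range is a compact subset of $U$. In a ball $O$, the new state is
\[
\big(G(I+\zeta\theta\,b\otimes\nu),\,S+\zeta\theta\Sigma\big)+o(1).
\]
If $d$ is small, this is as close as we wish to the point of the segment with parameter $\zeta\theta$. It therefore lies in $U$, and (b) holds with $O^\pm=\{\zeta=1,\,\theta=s_\pm\}$. By (\ref{new}), $V_k$ is also as close as we wish to $V_0$ in $O$. So the strict inequality in Definition \ref{def:sub}(a) is preserved, and the triple is a subsolution for large $k$.
\end{proof}

By Lemma \ref{lem:bounds}, uniform convergence of the maps $\xi_k$ implies that of their inverses.

\subsection{The density property}

\begin{thm}\label{thm:density}
If $U$ is relaxing, then $\U_\eta$ is dense in $\U$ under the $L^\infty$-norm for each $\eta>0$.
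\end{thm}

\begin{proof}
1. Starting from $g_0$, define functions on $U$ by
\[
g_{j+1}(z)=\inf\{\lambda_-g_j(z_-)+\lambda_+g_j(z_+)\},
\]
where the infimum is over all wave segments $[z_-,z_+]\subset U$ and weights with $z=\lambda_-z_-+\lambda_+z_+$. Small translations keep such a segment in $U$, so each $g_j$ is upper semicontinuous. The sequence decreases to a function that is convex on wave segments in $U$. Since $U$ is relaxing, $g_j\downarrow0$.

2. Fix a subsolution with state $z$, an index $j$, and $\tau>0$. At each Lebesgue point $w$ of $g_{j+1}\circ z$, choose a splitting with
\[
\lambda_-g_j(z_-)+\lambda_+g_j(z_+)<g_{j+1}(z(w))+\tau .
\]
Choose a tolerance less than $\tau$ such that $g_j<g_j(z_\pm)+\tau$ within that distance of $z_\pm$. Every sufficiently small ball $O$ centered at $w$ is allowed in Lemma \ref{lem:osc} and satisfies
\[
g_{j+1}(z(w))\,|O|\le\int_Og_{j+1}(z)+\tau|O| .
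\]
By Vitali's covering theorem, finitely many disjoint balls of this kind cover all of $Q$ but a set of measure less than $\tau$. Since $0\le g_j\le1$, Lemma \ref{lem:osc} gives subsolutions arbitrarily close to the original one whose states $\tilde z$ satisfy
\[
\int_Qg_j(\tilde z)\le\int_Qg_{j+1}(z)+C\tau,
\]
where $C$ depends only on $|Q|$.

3. Given a subsolution, use dominated convergence to choose $j$ with $\int_Qg_j(z)<\eta/2$. Applying Step 2 for the indices $j-1,\dots,0$ in turn, we obtain elements of $\U_\eta$ arbitrarily close to the given map.
\end{proof}

\section{Completion of the proofs}\label{sec:proofs}

\begin{proof}[Proofs of Theorems \ref{thm:1} and \ref{thm:2}]
1. \emph{The first subsolution.} Let $\bar\xi(\cdot,t)$ be the inverse of $\bar u(\cdot,t)$, with density $\bar\varrho$ and velocity $\bar V$. Extend $\bar\varrho\bar V$ by zero and put $\bar S=\mathcal A(\bar\varrho\bar V)$. This field is continuous on $\bar Q$.

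By Proposition \ref{pro:cover}, for some $\lambda$ the range of $(D\bar\xi,\bar S+\lambda I)$ lies in a relaxing set $U$. The range is connected, so by Lemma \ref{lem:H} we may take $U$ connected. Then $(\bar\xi,\bar S+\lambda I,0)$ is a subsolution, and $\bar u\in\U$. By Theorems \ref{thm:baire} and \ref{thm:density}, the Lipschitz solutions are residual in $\X$.

2. \emph{Oscillation in every ball.} Let $c_0>0$ be less than half the diameter of $\{G^{-1}\,|\,(G,S)\in U\}$. For a ball $O\subset\Omega_T$, let $\X_O$ be the set of $u\in\X$ such that the essential oscillation of $Du$ on $O$ is at most $c_0$. This set is closed, because uniform convergence in $\X$ implies weak$^*$ convergence of the gradients. We show that it is nowhere dense.

Let $u\in\U$ arise from $(\xi,S,q)$, and fix $w_0\in O$. Choose a ball $O'\subset\subset Q$ whose closure lies in the image of $O\setminus\{w_0\}$ under $(x,t)\mapsto(u(x,t),t)$. Let $Z$ be the set of $z\in U$ with the following property. For each $\eta>0$ there is a subsolution $(\tilde\xi,\tilde S,\tilde q)$ such that $\tilde\xi=\xi$ outside $O'$, $\|\tilde\xi-\xi\|_{L^\infty}<\eta$, and the state is within $\eta$ of $z$ somewhere in $O'$.

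The set $Z$ is nonempty and closed in $U$. If the midpoint of a wave segment in $U$ belongs to $Z$, then so do its ends. This follows from Lemma \ref{lem:osc}, applied to a small translate of the segment.

Every state near $z$ can be reached from $z$ by a bounded number of small moves along wave segments. For $S$, use rank-one increments. For $G$, multiply on the right by matrices $I+s\,e_i\otimes e_j$, where $(e_i)$ is now the standard basis and $i\ne j$ in \textbf{Case I}. These suffice by Gaussian elimination; in \textbf{Case I}, the diagonal factors come from the $LDU$ decomposition of $(I+s\,e_i\otimes e_j)(I+s'e_j\otimes e_i)$. Hence $Z$ is open, and so $Z=U$.

Choose $(G,S)\in U$ with $|G^{-1}-Du(w_0)|>c_0$. The maps $\tilde u$ provided by the definition of $Z$ are $C^1$, are arbitrarily close to $u$, and coincide with $u$ near $w_0$. For small $\eta$ they do not belong to $\X_O$. Thus $\X_O$ is nowhere dense.

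3. \emph{Conclusion.} Taking a countable base of balls $O$, we see that the nowhere $C^1$ Lipschitz solutions are residual in $\X$. An isolated point of $\X$ would belong both to this residual set and to $\U\subset C^1$, which is impossible. So the residual set meets the open set $\{\|u-\bar u\|_{L^\infty}<\varepsilon\}$ in uncountably many points. This proves Theorem \ref{thm:2}, and hence Theorem \ref{thm:1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:3}]
Omit the variable $t$ in Sections \ref{sec:approach} and \ref{sec:density} and in the preceding proof. That is, take $Q=\Omega'$, $V=V_0=0$ and $\bar S=0$, and drop the conditions on time derivatives. Section \ref{sec:geometry} does not involve $t$, and every step applies as written.
\end{proof}

\begin{remk}\label{rem:other}
Suppose only that $h\in C^3(0,\infty)$ is convex and that, for small $J$,
\[
J^2h''(J)\ge c>0,\qquad J|h'''(J)|\le Ch''(J).
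\]
This includes $h(J)=-\log J+c(J-1)^2$. Let $F_0$ have positive determinant and not be a multiple of a rotation. Then Theorems \ref{thm:1} and \ref{thm:3} hold for $u_0(x)=\lambda F_0x$ and all small $\lambda>0$.

Indeed, $p'\ge c$ and $\varrho|p''|\le Cp'$ for large $\varrho$, which is all that Lemma \ref{lem:bounds} needs. In the proof of Theorem \ref{thm:core}, take $\Lambda=0$ and choose $\varrho_0=\varrho_0(r)$ so large that $\varrho p'\ge rM$ for $\varrho>\varrho_0$. Then (\ref{Pi}) gives $|\beta|\le C/r$. So (\ref{omega}) and (\ref{neg}) hold, and the rest of that proof is unchanged. For $G=(\lambda F_0)^{-1}$ the shape $B$ is not $I$, so there is a good pair $(B,Y_*)$. For small $\lambda$, the constant state $(G,\sigma(G)+MY_*)$ lies in $U_0$ and provides the first subsolution.
\end{remk}

\begin{thebibliography}{GKY}

\bibitem[B1]{B1} J. M. Ball, \emph{Convexity conditions and existence theorems in nonlinear elasticity}, Arch. Rational Mech. Anal. \textbf{63} (1977), 337--403.

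\bibitem[B2]{B2} J. M. Ball, \emph{Some open problems in elasticity}, in: Geometry, Mechanics, and Dynamics, Springer, New York, 2002, 3--59.

\bibitem[BOP]{BOP} P. Bauman, N. C. Owen and D. Phillips, \emph{Maximum principles and a priori estimates for a class of problems from nonlinear elasticity}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{8} (1991), 119--157.

\bibitem[DS]{DS} C. De Lellis and L. Sz\'ekelyhidi, Jr., \emph{The Euler equations as a differential inclusion}, Ann. of Math. \textbf{170} (2009), 1417--1436.

\bibitem[EG]{EG} L. C. Evans and R. F. Gariepy, \emph{On the partial regularity of energy-minimizing, area-preserving maps}, Calc. Var. Partial Differential Equations \textbf{9} (1999), 357--372.

\bibitem[Fa]{Fa} D. Faraco, \emph{Milton's conjecture on the regularity of solutions to isotropic equations}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{20} (2003), 889--909.

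\bibitem[GKY]{GKY} B. Guo, S. Kim and B. Yan, \emph{Irregular diffusions and loss of regularity in polyconvex gradient flows}, arXiv:2601.01035.

\bibitem[Ho]{Ho} K. H\"ollig, \emph{Existence of infinitely many solutions for a forward backward heat equation}, Trans. Amer. Math. Soc. \textbf{278} (1983), 299--316.

\bibitem[KY]{KY} S. Kim and B. Yan, \emph{On Lipschitz solutions for some forward-backward parabolic equations}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{35} (2018), 65--100.

\bibitem[Ki]{Ki} B. Kirchheim, \emph{Rigidity and geometry of microstructures}, Lecture Notes 16, Max Planck Institute for Mathematics in the Sciences, Leipzig, 2003.

\bibitem[KS]{KS} R. J. Knops and C. A. Stuart, \emph{Quasiconvexity and uniqueness of equilibrium solutions in nonlinear elasticity}, Arch. Rational Mech. Anal. \textbf{86} (1984), 233--249.

\bibitem[LY]{LY} M. Liao and B. Yan, \emph{Divergence-form equations admitting nowhere $C^1$ Lipschitz weak solutions}, arXiv:2602.17012.

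\bibitem[MRS]{MRS} S. M\"uller, M. O. Rieger and V. \v Sver\'ak, \emph{Parabolic systems with nowhere smooth solutions}, Arch. Ration. Mech. Anal. \textbf{177} (2005), 1--20.

\bibitem[MS1]{MS1} S. M\"uller and V. \v Sver\'ak, \emph{Convex integration with constraints and applications to phase transitions and partial differential equations}, J. Eur. Math. Soc. \textbf{1} (1999), 393--422.

\bibitem[MS2]{MS2} S. M\"uller and V. \v Sver\'ak, \emph{Convex integration for Lipschitz mappings and counterexamples to regularity}, Ann. of Math. \textbf{157} (2003), 715--742.

\bibitem[Ne]{Ne} J. Ne\v cas, \emph{Sur les normes \'equivalentes dans $W_p^{(k)}(\Omega)$ et sur la coercivit\'e des formes formellement positives}, in: \'Equations aux d\'eriv\'ees partielles, Presses de l'Universit\'e de Montr\'eal, 1966.

\bibitem[Sz]{Sz} L. Sz\'ekelyhidi, Jr., \emph{The regularity of critical points of polyconvex functionals}, Arch. Ration. Mech. Anal. \textbf{172} (2004), 133--152.

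\bibitem[Y1]{Y1} B. Yan, \emph{Convex integration for diffusion equations and Lipschitz solutions of polyconvex gradient flows}, Calc. Var. Partial Differential Equations \textbf{59} (2020).

\bibitem[Y2]{Y2} B. Yan, \emph{On nonuniqueness and nonregularity for gradient flows of polyconvex functionals}, Calc. Var. Partial Differential Equations \textbf{63} (2024).

\bibitem[Zh]{Zh} K. Zhang, \emph{On existence of weak solutions for one-dimensional forward-backward diffusion equations}, J. Differential Equations \textbf{220} (2006), 322--353.

\end{thebibliography}

\end{document}
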